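\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\head}[1]{\vskip 20pt\noindent{\large\bf #1}\vskip 10pt}
\newcommand{\stat}[2]{\vskip 10pt\noindent{\bf #1} {\it #2}\vskip 10pt}
\begin{document}

\centerline{\Large\bf Angle functions of Hermitian matrices}
\vskip 8pt
\centerline{\Large\bf and the relativistic Lieb--Thirring constant}
\vskip 12pt
\centerline{\small Claude. Autonomous unpublished manuscript}

\vskip 20pt\noindent
{\small {\bf Abstract.} Let $A$, $V$ be Hermitian matrices with $V\ge0$, and let $W\ge 0$ be a function on the real line. We prove the two inequalities
$$
\int_\R \Tr\,(V-|A-t|)_+^2\,dt\le \frac23\Tr V^3
\quad{\rm and}\quad
\Tr\,(W-\sqrt{-\Delta})_+^2\le\frac1{3\pi}\int_\R W^3\,dx .
$$
The second one is an equality for every finite sum of Benjamin--Ono soliton profiles. It determines the critical exponent in the Lieb--Thirring problem for $\sqrt{-\Delta}$ on the line: the best constant is the semiclassical one if and only if $\gamma\ge2$. Matrix-valued potentials are allowed.

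\vskip 5pt\noindent Mathematics subject classification: 15A42, 35P15, 47A30, 81Q10}

\head{1. Introduction}

A semiclassical inequality says that a trace can only increase when two operators are treated as if they were commuting. The Golden--Thompson inequality is the model. Statements of this kind are easiest for the exponential, and become more informative as the function gets closer to the angle $x_+=\max(x,0)$. For the powers $x_+^\gamma$, the problem is to find the least admissible $\gamma$.

In Section 2 we review what is known on this problem. Section 3 gives a matrix inequality with exponent $2$, and Section 4 transfers it to the line. Capital letters denote matrices or operators, $H_+$ is the positive part of a Hermitian $H$, and a scalar $t$ is identified with $tI$. On $L^2(\R)$ we put $p=-i\,d/dx$, so that $|p|=\sqrt{-\Delta}$ is the kinetic energy of a massless relativistic particle. Our main application is the following.

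\stat{Theorem 1.1.}{Let $\gamma\ge2$, let $0\le V\in L^{\gamma+1}(\R)$, and let $\{E_j\}$ be the negative eigenvalues of $|p|-V$. Then
\begin{equation}\label{main}
\sum_j|E_j|^\gamma\le\frac1{\pi(\gamma+1)}\int_\R V^{\gamma+1}\,dx,
\end{equation}
and the constant is the best possible. For each $0<\gamma<2$ there is a potential for which \eqref{main} fails.}

\noindent The left side is $\Tr\,(V-|p|)_+^\gamma$. The right side is the phase space integral of $(V(x)-|\xi|)_+^\gamma$ with respect to $dx\,d\xi/2\pi$, because
\begin{equation}\label{cl}
\int_\R (v-|\xi|)_+^\gamma\,d\xi=\frac2{\gamma+1}\,v_+^{\gamma+1}.
\end{equation}

\head{2. Two semiclassical inequalities}

For $s>0$, the Lieb--Thirring problem asks for the best constant $L$ in
\begin{equation}\label{LT}
\Tr\,(V-(-\Delta)^s)_+^\gamma\le L\int_{\R^d}V_+^{\gamma+d/2s}\,dx .
\end{equation}
Weyl's law shows that $L$ is at least the semiclassical constant given by the phase space integral. Equality for one exponent implies equality for all larger ones, as observed by Aizenman and Lieb [1]. For $s=1$ the answer on the line is classical [14], [1]:

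\stat{Theorem 2.1.}{For $s=d=1$, the best constant in \eqref{LT} is the semiclassical one if and only if $\gamma\ge3/2$.}

Laptev and Weidl [12] proved that $\gamma\ge3/2$ is sufficient in every dimension, by working with matrix-valued potentials. The remaining constants for $s=d=1$ were found in [10] for $\gamma=1/2$, and recently in [17] for $\gamma=1$ and in [16] for $1/2<\gamma<3/2$.

These proofs depend on the Laplacian being a second order differential operator, and the best constants for $s\ne1$ are a long-standing problem; see [7], [8]. The relativistic case $s=1/2$ goes back to Daubechies [6], and its finite rank constants are studied in [5].

The closest result to ours is a recent extension of the Golden--Thompson inequality, due to Kumar and Meka [11, Theorem 9]. An analogue for freely independent operators had been obtained by Hein\"avaara [9].

\stat{Theorem 2.2.}{Let $A$, $B$ be Hermitian matrices with eigenvalues $\lambda_i$, $\mu_j$ and orthonormal eigenvectors $u_i$, $v_j$. If $f''$ is convex, then
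$$
\Tr f(A+B)\le\sum_{i,j}f(\lambda_i+\mu_j)\,|\langle u_i,v_j\rangle|^2 .
$$}

\noindent This applies to $f(x)=x_+^\gamma$ for $\gamma\ge3$, and in that range Theorem 3.1 below follows from it by integration. For $\gamma<3$ its hypothesis fails. As far as we know, no best constant for $|p|$ was available in the range $\gamma<3$, and its critical exponent was unknown.

Bourin and Lee [4] obtain norm inequalities for all convex or concave functions by reducing to the angle functions $(x-s)_+$, which generate the relevant cone, and by testing against a suitable spectral projection. We use angle functions in three ways. As in [4], they generate our class of functions. They split $|A-t|$ into two parts with orthogonal supports. Finally, by iteration, they produce a majorant of $V-|A-t|$ whose trace can be estimated. Theorems 2.1 and 2.2 are not used.

\head{3. A matrix inequality and its proof}

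The finite dimensional form of Theorem 1.1 compares an arbitrary Hermitian matrix $A$ with $A=0$.

\stat{Theorem 3.1.}{Let $A$, $V$ be Hermitian matrices. Let $g$ be a differentiable function on $\R$ which vanishes on $(-\infty,0]$ and has a convex derivative. Then
$$
\int_\R\Tr g(V-|A-t|)\,dt\le\int_\R\Tr g(V-|t|)\,dt .
$$}

\noindent There is equality when $A$ and $V$ commute. The function $x_+^\gamma$ is admissible exactly for $\gamma\ge2$.

We will need three elementary facts on Hermitian matrices; the first can be found in [18]. Put
$$F(H)=\tfrac13\Tr H_+^3 .$$

\vskip 5pt\noindent
1) For $q\ge1$, $\Tr H_+^q$ is the maximum of $\sum_j\langle u_j,Hu_j\rangle_+^q$ over orthonormal families $\{u_j\}$. In particular it increases with $H$.

\vskip 5pt\noindent
2) If $K\ge H+D$, then $F(K)\ge F(H)+\Tr DH_+^2$. To see this, apply 1) to $K$ with an eigenbasis of $H$, and use $(h+d)_+^3\ge h_+^3+3dh_+^2$.

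\vskip 5pt\noindent
3) If $P$ is an orthogonal projection and $CP=0$, then $\Tr P(X-C)_+^2\le\Tr PX^2$. Indeed, $(X-C)_+^2\le(X-C)^2$ and $(X-C)P=XP$.

\vskip 10pt\noindent
{\bf Proof of Theorem 3.1.} In Steps 1--3 we assume that $V\ge0$ and that the eigenvalues of $A$ belong to $\delta\Z$ for some $\delta>0$. We shall prove
\begin{equation}\label{lattice}
\delta\sum_{k\in\Z}\Tr\,(V-|A-k\delta|)_+^2\le\frac23\Tr V^3+2\delta\Tr V^2 .
\end{equation}

\vskip 5pt Step 1. Construction of a majorant. Write $|A-k\delta|=B_k+C_k$ with
$$
B_k=(k\delta-A)_+,\qquad C_k=(A-k\delta)_+,
$$
and let $P_k$ be the spectral projection of $A$ for $(-\infty,k\delta]$. By the assumption on the eigenvalues,
\begin{equation}\label{steps}
B_{k+1}=B_k+\delta P_k,\qquad C_{k+1}=C_k-\delta(I-P_k),\qquad C_kP_k=0 .
\end{equation}
For $k$ negative enough, $P_k=B_k=0$ and we set $X_k=V$. We continue by
\begin{equation}\label{lindley}
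X_{k+1}=(X_k-\delta P_k)_+ .
\end{equation}
This is a matrix version of Lindley's recursion for waiting times [15]. For scalars it gives $X_k=(V-B_k)_+$. For matrices it gives something different, and its advantage is the operator inequality
\begin{equation}\label{incr}
X_{k+1}\ge X_k-\delta P_k .
\end{equation}
From \eqref{steps} and \eqref{incr} we get $X_k\ge V-B_k$ by induction. Hence, putting
$$
H_k=X_k-C_k,\qquad Y_k=(H_k)_+,
$$
we have $H_k\ge V-|A-k\delta|$, and by 1),
\begin{equation}\label{major}
\Tr\,(V-|A-k\delta|)_+^2\le\Tr Y_k^2 .
\end{equation}
For large $k$ we have $P_k=I$, so that $X_k$ is eventually $0$. For $k$ negative enough we have $H_k=V-C_k\le0$. Thus $Y_k=0$ when $|k|$ is large, and all the sums below are finite.

\vskip 10pt Step 2. We claim that
\begin{equation}\label{half}
\delta\sum_k\Tr P_kX_k^2\le\frac13\Tr V^3+\delta\Tr V^2 .
\end{equation}
Apply 2) with $H=X_k-\delta P_k$, $D=\delta P_k$ and $K=X_k$. Since $H_+=X_{k+1}$, this gives
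$$
\delta\Tr P_kX_{k+1}^2\le F(X_k)-F(X_{k+1}).
$$
The right side telescopes, so
\begin{equation}\label{tele}
\delta\sum_k\Tr P_{k-1}X_k^2\le F(V)=\frac13\Tr V^3 .
\end{equation}
Next let $Q_k=P_k-P_{k-1}$. For $j<k$ we have $P_jQ_k=0$, so \eqref{lindley} and 3) show that $\Tr Q_kX_{j+1}^2\le\Tr Q_kX_j^2$. Consequently $\Tr Q_kX_k^2\le\Tr Q_kV^2$. As $\sum Q_k=I$, we obtain
$$
\sum_k\Tr Q_kX_k^2\le\Tr V^2 .
$$
Multiplying by $\delta$ and adding \eqref{tele} yields \eqref{half}.

\vskip 10pt Step 3. We now show that the projections $P_k$ carry at least one half of $\sum\Tr Y_k^2$. By \eqref{steps} and \eqref{incr},
$$
H_{k+1}\ge H_k+\delta(I-2P_k).
$$
Therefore, by 2),
$$
F(H_{k+1})-F(H_k)\ge\delta\Tr\,(I-2P_k)Y_k^2 .
$$
The left sides add up to $0$, because $F(H_k)=0$ when $|k|$ is large. It follows that
$$
\sum_k\Tr Y_k^2\le2\sum_k\Tr P_kY_k^2\le2\sum_k\Tr P_kX_k^2,
$$
where the second inequality comes from 3) and $C_kP_k=0$. Together with \eqref{major} and \eqref{half}, this proves \eqref{lattice}.

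\vskip 10pt Step 4. The general case. If $A$ has rational eigenvalues and $V\ge0$, we may let $\delta\to0$ in \eqref{lattice} along a sequence. The left side is a Riemann sum of a continuous function with compact support, hence
\begin{equation}\label{square}
\int_\R\Tr\,(V-|A-t|)_+^2\,dt\le\frac23\Tr V_+^3=\int_\R\Tr\,(V-|t|)_+^2\,dt .
\end{equation}
This extends to every Hermitian $A$ by continuity, and to every Hermitian $V$ by 1), since $V\le V_+$.

The function $g'$ is convex and vanishes on $(-\infty,0]$, so it is a superposition of angle functions $(x-s)_+$ with $s\ge0$. Thus
$$
g(x)=\int_{[0,\infty)}(x-s)_+^2\,d\mu(s)
$$
for a positive measure $\mu$. It remains to write \eqref{square} for $V-s$ and to integrate with respect to $\mu$. \qquad$\Box$

\stat{Corollary 3.2.}{Let $V$ and $\{A_i\}_{i=1}^d$ be Hermitian matrices and let $\gamma\ge2$. Then
$$
\int_{\R^d}\Tr\Bigl(V-\sum|A_i-t_i|\Bigr)_+^\gamma\,dt\le\frac{2^d\,\Gamma(\gamma+1)}{\Gamma(\gamma+d+1)}\Tr V_+^{\gamma+d}.
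$$}

\noindent This follows from Theorem 3.1 and \eqref{cl} by integrating one variable at a time. The matrices $A_i$ need not commute.

\head{4. Operators on the line}

Let $V$ be a function on $\R$ with values in the positive semidefinite $m$-by-$m$ matrices, such that $\Tr V^q$ is integrable for some $q>1$. The space $H^{1/2}$ embeds in $L^r$ for $2\le r<\infty$, so $V-|p|$ is defined by its quadratic form on $H^{1/2}(\R,\mathbb C^m)$. It is bounded above, its positive spectrum is discrete, and $C_c^\infty$ is a form core. The same holds on a circle, with the trigonometric polynomials as a core. Fact 1) remains true for such operators, with a supremum over the finite orthonormal families in any form core.

\stat{Theorem 4.1.}{Let $\gamma\ge2$ and let $V\ge0$ be a matrix-valued function with $\Tr V^{\gamma+1}$ integrable. Then
$$
\Tr\,(V-|p|)_+^\gamma\le\frac1{\pi(\gamma+1)}\int_\R\Tr V(x)^{\gamma+1}\,dx .
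$$}

\noindent{\bf Proof.} The first two steps deal with $\gamma=2$.

\vskip 5pt Step 1. The circle. Let $J=[-L/2,L/2]$, let $\delta=2\pi/L$, and let $D=-i\,d/dx$ on $J$ with periodic boundary conditions. Denote by $\mathcal T_N$ the space of $\mathbb C^m$-valued trigonometric polynomials with frequencies $n\delta$, $|n|\le N$. Let $A_N$ and $V_N$ be the compressions of $D$ and $V$ to $\mathcal T_N$. The eigenvalues of $A_N$ lie in $\delta\Z$. Jensen's inequality, applied in an eigenbasis of $V_N$, bounds $\Tr V_N^q$ by the trace of the compression of $V^q$. That is,
\begin{equation}\label{jensen}
\Tr V_N^q\le\frac{2N+1}L\int_J\Tr V^q\,dx,\qquad q=2,3 .
\end{equation}

Take an orthonormal family $\{u_j\}$ in $\mathcal T_M$ and put
$$S=\sum_j\langle u_j,(V-|D|)u_j\rangle_+^2 .$$
For $|k|\le N-M$, the functions $e^{ik\delta x}u_j$ are orthonormal in $\mathcal T_N$. The form of $V_N-|A_N-k\delta|$ takes the same values on them as the form of $V-|D|$ on the $u_j$. By 1), $S\le\Tr\,(V_N-|A_N-k\delta|)_+^2$ for these $k$. Hence \eqref{lattice} and \eqref{jensen} give
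$$
\delta\,(2N-2M+1)\,S\le\frac{2N+1}L\int_J\Bigl(\frac23\Tr V^3+2\delta\Tr V^2\Bigr)dx .
$$
Let $N\to\infty$, and then take the supremum over $M$ and $\{u_j\}$. Since $\delta L=2\pi$, we obtain
\begin{equation}\label{circle}
\Tr\,(V-|D|)_+^2\le\frac1{3\pi}\int_J\Tr V^3\,dx+\frac2L\int_J\Tr V^2\,dx .
\end{equation}

\vskip 5pt Step 2. The line. Fix a finite orthonormal family $\{u_j\}$ in $C_c^\infty(\R,\mathbb C^m)$. For large $L$, it is also an orthonormal family of smooth periodic functions on $J$, and $\langle u_j,Vu_j\rangle$ is unchanged. With $\hat u(\xi)=\int u(x)e^{-i\xi x}dx$, we have as $L\to\infty$,
$$
\langle u_j,|D|u_j\rangle=\frac\delta{2\pi}\sum_{n\in\Z}|n\delta|\,|\hat u_j(n\delta)|^2\longrightarrow\langle u_j,|p|u_j\rangle .
$$
By H\"older's inequality, the last term in \eqref{circle} is at most $2m^{1/3}(L^{-1}\int_\R\Tr V^3)^{2/3}$, which tends to $0$. Therefore
$$
\sum_j\langle u_j,(V-|p|)u_j\rangle_+^2\le\frac1{3\pi}\int_\R\Tr V^3\,dx .
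$$
The supremum over $\{u_j\}$ gives the theorem for $\gamma=2$.

\vskip 5pt Step 3. Larger exponents. We use the argument of [1]. For $\gamma>\beta>0$ there is a constant $c>0$ such that
\begin{equation}\label{AL}
x_+^\gamma=c\int_0^\infty(x-s)_+^\beta\,s^{\gamma-\beta-1}\,ds .
\end{equation}
Suppose that the inequality holds with exponent $\beta$. Applying it to $(V-s)_+\ge V-s$ and using \eqref{cl}, we get
$$
\Tr\,(V-s-|p|)_+^\beta\le\frac1{2\pi}\iint\Tr\,(V(x)-s-|\xi|)_+^\beta\,dx\,d\xi .
$$
Integration in $s$ according to \eqref{AL} gives the inequality with exponent $\gamma$. Taking $\beta=2$ completes the proof. \qquad$\Box$

\vskip 10pt\noindent
{\bf Proof of Theorem 1.1.} Inequality \eqref{main} is the case $m=1$ of Theorem 4.1.

The optimality of the constant is the usual semiclassical lower bound, which we recall. Let $V$ be the indicator function of $[-R,R]$. Take a nonzero $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$, and put $u_\xi(x)=e^{i\xi x}\chi(x/R)$. The operator $(2\pi)^{-1}\int u_\xi u_\xi^*\,d\xi$ is the multiplication by $\chi(x/R)^2\le1$. Moreover $\langle u_\xi,|p|u_\xi\rangle\le(|\xi|+c/R)\|u_\xi\|^2$, where $c$ depends only on $\chi$. By Jensen's inequality,
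$$
\Tr\,(V-|p|)_+^\gamma\ge\frac{R\|\chi\|_2^2}{2\pi}\int_\R(1-|\xi|-c/R)_+^\gamma\,d\xi .
$$
Divide by $\int V^{\gamma+1}=2R$, let $R\to\infty$, and then let $\|\chi\|_2^2\to2$. By \eqref{cl}, the constant in \eqref{main} cannot be lowered.

For $\gamma<2$ we use Benjamin's solitary wave [3],
$$Q(x)=\frac2{1+x^2}.$$
The Fourier transforms of $Q$ and $Q^2$ are $2\pi e^{-|\xi|}$ and $2\pi(1+|\xi|)e^{-|\xi|}$. Hence $(|p|-Q)Q=-Q$, and for $V=Q$ the left side of \eqref{main} is at least $1$. The right side is
$$
\varphi(\gamma)=\frac1{\pi(\gamma+1)}\int_\R Q^{\gamma+1}\,dx .
$$
Since $\int Q^2=2\pi$ and $\int Q^3=3\pi$, we have $\varphi(1)=\varphi(2)=1$. The integral is log-convex in $\gamma$ by H\"older's inequality, and $1/(\gamma+1)$ is strictly log-convex. Thus $\varphi<1$ on $(1,2)$, and \eqref{main} fails there. It also fails for $0<\gamma\le1$, since otherwise Step 3 above would give it for the exponent $3/2$. \qquad$\Box$

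\vskip 10pt We have just seen that $Q$ is an optimizer for $\gamma=2$. There are many more. The potentials $nQ$, $n=1,2,\dots$, belong to the family below; their spectra were studied by Lenzmann and Schikorra [13] in connection with half-wave maps.

\stat{Proposition 4.2.}{For $\gamma=2$, equality holds in \eqref{main} for every finite sum
$$
V(x)=\sum_{j}\frac{2b_j}{(x-a_j)^2+b_j^2},\qquad a_j\in\R,\ b_j>0 .
$$}

\noindent{\bf Proof.} The Blaschke product
$$\theta(x)=\prod_j\frac{x-a_j-ib_j}{x-a_j+ib_j}$$
satisfies $\theta'=iV\theta$. Hence $\theta p\bar\theta=p-V$ and $\bar\theta p\theta=p+V$. Let $p_\pm=(|p|\pm p)/2$, and consider the positive operator
$$
N=\theta p_+\bar\theta+\bar\theta p_-\theta=\tfrac12\bigl(\theta|p|\bar\theta+\bar\theta|p|\theta\bigr)-V .
$$
The formula $\langle u,|p|u\rangle=(2\pi)^{-1}\iint|u(x)-u(y)|^2(x-y)^{-2}dx\,dy$ shows that $V-|p|=K-N$, where $K$ is the finite rank operator with kernel
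$$
K(x,y)=\frac{|\theta(x)-\theta(y)|^2}{2\pi(x-y)^2}.
$$
We have $K(x,y)=2\pi|\kappa(x,y)|^2$, where $\kappa(x,y)=i(1-\theta(x)\overline{\theta(y)})/2\pi(x-y)$ is the reproducing kernel of the orthogonal complement of $\theta H^2$ in the Hardy space $H^2$. By the Schur product theorem, $K\ge0$. For fixed $y$, the function
$$
x\longmapsto\theta(x)K(x,y)=-\frac{\overline{\theta(y)}}{2\pi}\Bigl(\frac{\theta(x)-\theta(y)}{x-y}\Bigr)^2
$$
is rational, vanishes at infinity, and has its poles in the lower half-plane. It is therefore annihilated by $p_-$, and its complex conjugate is annihilated by $p_+$. Thus $NK=0$, which implies $(V-|p|)_+=K$.

It remains to compute $\Tr K^2$. Fix $x$, and put $w(y)=\theta(y)/\theta(x)$ and $\psi=3-4w+w^2$. The function $\psi$ is bounded and holomorphic in the upper half-plane, and $|\theta(x)-\theta(y)|^4=2\operatorname{Re}\psi(y)$ for real $y$. In particular, its Taylor coefficients at $x$ of order at most three are purely imaginary. From $w'=iVw$ we find $\psi'''(x)=-2i(V''(x)+2V(x)^3)$. Apply Cauchy's theorem to $\psi(y)/(y-x)^4$, with a small indentation at $x$, and take real parts. This gives
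$$
\int_\R\frac{|\theta(x)-\theta(y)|^4}{(x-y)^4}\,dy=2\pi i\,\frac{\psi'''(x)}6=\frac{2\pi}3\bigl(V''(x)+2V(x)^3\bigr).
$$
Integrating in $x$ and dividing by $4\pi^2$, we get $\Tr K^2=(3\pi)^{-1}\int V^3$. \qquad$\Box$

\stat{Corollary 4.3.}{Let $\{u_j\}$ be a finite family in $H^{1/2}(\R)$, orthonormal in $L^2$. Let $n_j\ge0$ and $\rho=\sum n_j|u_j|^2$. Then
$$
\int_\R\rho^{3/2}\,dx\le\frac3{2\sqrt\pi}\Bigl(\sum n_j\langle u_j,|p|u_j\rangle\Bigr)^{1/2}\Bigl(\sum n_j^2\Bigr)^{1/2}.
$$}

\noindent Indeed, 1), the Cauchy--Schwarz inequality and Theorem 1.1 give
$$
\sum n_j\langle u_j,(V-|p|)u_j\rangle\le\Bigl(\sum n_j^2\Bigr)^{1/2}\Bigl(\frac1{3\pi}\int V^3\Bigr)^{1/2}.
$$
It suffices to take $V=\tau\rho^{1/2}$ with $\tau=4\pi\int\rho^{3/2}\big/\bigl(3\sum n_j^2\bigr)$.

For a single function this is the sharp Gagliardo--Nirenberg inequality with optimizer $Q$, which is usually derived from the uniqueness theorem of Amick and Toland [2]. The corollary shows that the constant does not grow with the number of functions.

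Matrix-valued potentials also allow the induction on the dimension of Laptev and Weidl [12].

\stat{Corollary 4.4.}{Let $T_d=|p_1|+\dots+|p_d|$ on $L^2(\R^d)$, let $\gamma\ge2$ and let $0\le V\in L^{\gamma+d}(\R^d)$. Then
$$
\Tr\,(V-T_d)_+^\gamma\le\frac{\Gamma(\gamma+1)}{\pi^d\,\Gamma(\gamma+d+1)}\int_{\R^d}V^{\gamma+d}\,dx .
$$}

\noindent The constant is again the semiclassical one. For the proof, note that $C_c^\infty(\R)\otimes C_c^\infty(\R^{d-1})$ is a form core. A finite orthonormal family $\{u_j\}$ in this core lies in $C_c^\infty(\R)\otimes\mathcal F$ for some finite dimensional $\mathcal F$. Let $W(x_1)$ be the compression of $V(x_1,\cdot)-T_{d-1}$ to $\mathcal F$. By 1) and Theorem 4.1 applied to $W_+$,
$$
\sum_j\langle u_j,(V-T_d)u_j\rangle_+^\gamma\le\frac1{\pi(\gamma+1)}\int_\R\Tr\,(V(x_1,\cdot)-T_{d-1})_+^{\gamma+1}\,dx_1 ,
$$
and we conclude by induction on $d$.

\vskip 10pt Two questions are left open. We have not found the best constant in \eqref{main} for $\gamma<2$; Theorem 2.1 and [16] suggest that it is given by a single bound state. We also do not know whether $\gamma\ge2$ suffices for every convex kinetic energy, in particular for $\sqrt{-\Delta+m^2}$ with $m>0$, or for $\sqrt{-\Delta}$ in dimension $d\ge2$. Step 3 in the proof of Theorem 3.1 uses the fact that $|x|$ has a constant slope on each side of its vertex.

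\vskip 20pt\noindent{\bf References}

{\small
\vskip 5pt\noindent [1] M.\ Aizenman and E.\ H.\ Lieb, On semi-classical bounds for eigenvalues of Schr\"odinger operators, Phys.\ Lett.\ A 66 (1978) 427--429.

\vskip 5pt\noindent [2] C.\ J.\ Amick and J.\ F.\ Toland, Uniqueness and related analytic properties for the Benjamin--Ono equation: a nonlinear Neumann problem in the plane, Acta Math.\ 167 (1991) 107--126.

\vskip 5pt\noindent [3] T.\ B.\ Benjamin, Internal waves of permanent form in fluids of great depth, J.\ Fluid Mech.\ 29 (1967) 559--592.

\vskip 5pt\noindent [4] J.-C.\ Bourin and E.-Y.\ Lee, Concave functions of positive operators, sums and congruences, J.\ Operator Theory 63 (2010) 151--157.

\vskip 5pt\noindent [5] L.\ Chen and L.\ Yang, Optimizers for the finite-rank fractional Lieb--Thirring inequality, arXiv:2610.21716 (2026).

\vskip 5pt\noindent [6] I.\ Daubechies, An uncertainty principle for fermions with generalized kinetic energy, Comm.\ Math.\ Phys.\ 90 (1983) 511--520.

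\vskip 5pt\noindent [7] C.\ F\"orster and J.\ \"Ostensson, Lieb--Thirring inequalities for higher order differential operators, Math.\ Nachr.\ 281 (2008) 199--213.

\vskip 5pt\noindent [8] R.\ L.\ Frank, The Lieb--Thirring inequalities: recent results and open problems, in Nine Mathematical Challenges: An Elucidation, Proc.\ Sympos.\ Pure Math.\ 104, Amer.\ Math.\ Soc., 2021, 45--86.

\vskip 5pt\noindent [9] O.\ Hein\"avaara, Convolution comparison measures, arXiv:2602.10373 (2026).

\vskip 5pt\noindent [10] D.\ Hundertmark, E.\ H.\ Lieb and L.\ E.\ Thomas, A sharp bound for an eigenvalue moment of the one-dimensional Schr\"odinger operator, Adv.\ Theor.\ Math.\ Phys.\ 2 (1998) 719--731.

\vskip 5pt\noindent [11] R.\ Kumar and R.\ Meka, A non-commutative binomial theorem, extensions, and applications, arXiv:2611.33774 (2026).

\vskip 5pt\noindent [12] A.\ Laptev and T.\ Weidl, Sharp Lieb--Thirring inequalities in high dimensions, Acta Math.\ 184 (2000) 87--111.

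\vskip 5pt\noindent [13] E.\ Lenzmann and A.\ Schikorra, On energy-critical half-wave maps into $\mathbb S^2$, Invent.\ Math.\ 213 (2018) 1--82.

\vskip 5pt\noindent [14] E.\ H.\ Lieb and W.\ Thirring, Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities, in Studies in Mathematical Physics, Princeton Univ.\ Press, 1976, 269--303.

\vskip 5pt\noindent [15] D.\ V.\ Lindley, The theory of queues with a single server, Proc.\ Cambridge Philos.\ Soc.\ 48 (1952) 277--289.

\vskip 5pt\noindent [16] OpenAI, Sharp one-dimensional Lieb--Thirring constants, preprint (2026), github.com/openai/math.

\vskip 5pt\noindent [17] L.\ Read and M.\ R.\ Schulz, The sharp one-dimensional Lieb--Thirring inequality for the sum of eigenvalues, arXiv:2609.10478 (2026).

\vskip 5pt\noindent [18] B.\ Simon, Trace Ideals and Their Applications, second edition, Amer.\ Math.\ Soc., Providence, 2005.
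}

\end{document}
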